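\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\Mah}{\operatorname{Mah}}

\begin{document}
\title{Quasi-isometric rigidity for generic solvable linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statements of results}

Eskin, Fisher and Whyte proved rigidity for Sol and for the lamplighter
groups by showing that their quasi-isometries respect height
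\cite{EFW1,EFW2}. Peng \cite{P} and Dymarz \cite{Dym} extended this to large
classes of polycyclic groups, and the class of all virtually polycyclic groups
was recently shown to be quasi-isometrically rigid \cite{O}. All of these
groups are modeled on Lie groups or on horocyclic products of locally finite
trees, and the proofs compare volumes in the models.

A typical finitely generated solvable linear group has no such model. Two
generic triangular matrices generate a group that contains free abelian
subgroups of every rank. In this paper we prove height rigidity, and deduce
quasi-isometric rigidity, for these groups. The derived length is arbitrary,
and we assume neither finite presentability nor a splitting as a semidirect
product.

We first describe the groups. Let $G$ be a finitely generated group of upper
triangular matrices in $GL_m(\C)$. Let $N$ be the subgroup of matrices whose
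diagonal entries are all $1$, and let $\pi:G\to Q=G/N$ be the quotient map,
which we call the \emph{height}. Order the positions $(i,j)$ with $i<j$ first
by $j-i$ and then by $i$. The \emph{leading position} of $u\in N\setminus\{1\}$
is the first position with $u_{ij}\ne0$. A \emph{weight} of $G$ is a character
$\chi(g)=g_{ii}/g_{jj}$, where $(i,j)$ is the leading position of some element
of $N$.

\begin{definition}
The group $G$ is \emph{transcendental} if $N\neq 1$ and $\chi(g)$ is a
transcendental number for every weight $\chi$ and every $g\in G\setminus N$.
In this case $Q\cong\Z^d$, and we call $d$ the \emph{height rank} of $G$.
\end{definition}

The following groups are transcendental of height rank $d\ge 2$.
\begin{itemize}
\item[(a)] Any nonabelian group generated by $d$ upper triangular matrices
whose $md$ diagonal entries are algebraically independent. For $m\ge2$, this
includes almost every $d$-tuple of upper triangular matrices.
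\item[(b)] The groups $\Z[\alpha_1^{\pm1},\dots,\alpha_d^{\pm1}]\rtimes\Z^d$,
where the $\alpha_i\in\C^*$ act by multiplication and no nontrivial monomial
in them is algebraic. Among these are $\Z\wr\Z^d$ and Baumslag's finitely
presented metabelian group, for which $(\alpha_1,\alpha_2)=(x,1+x)$.
\item[(c)] The free metabelian group on $d$ generators, in its Magnus
representation.
\end{itemize}

Farb and Mosher asked which classes of solvable groups are quasi-isometrically
rigid \cite{FM}. For these groups we prove:

\begin{theorem}\label{thm:rigid}
Let $G$ be transcendental of height rank $d\ge2$, and let $\Gamma$ be any
finitely generated group quasi-isometric to $G$. Then $\Gamma$ has a locally
virtually nilpotent normal subgroup $K$ such that $\Gamma/K$ is a virtually
metabelian, cocompact group of isometries of $\R^d$. In particular, $\Gamma$
is elementary amenable.
\end{theorem}

\head{Remark:} One cannot conclude that $\Gamma$ is virtually solvable. By
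Dyubina's construction \cite{Dyu}, $\Z\wr\Z^2$ is quasi-isometric to
$(\Z\times A_5)\wr\Z^2$.

\medskip
We also obtain an invariant for the classification problem. Let $\Sigma(G)$
be the set of nonzero $\lambda\in\operatorname{Hom}(Q,\R)$ for which
$\{\lambda\circ\pi\ge0\}$ spans a connected subgraph of the Cayley graph. This
is the part of the Bieri--Neumann--Strebel invariant \cite{BNS} that consists
of characters of $Q$.

\begin{theorem}\label{thm:sigma}
Let $G$ and $G'$ be quasi-isometric transcendental groups of height rank at
least $2$. Then there is a linear isomorphism $A:Q\otimes\R\to Q'\otimes\R$
such that $\lambda\in\Sigma(G')$ if and only if $\lambda\circ A\in\Sigma(G)$.
\end{theorem}

For example, let $f\in\Z[x_1^{\pm1},\dots,x_d^{\pm1}]$ be absolutely
irreducible. Suppose that its Newton polytope has dimension $d\ge2$ and that
the coefficients at the vertices are $\pm1$. Then
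$\Z[x_1^{\pm1},\dots,x_d^{\pm1}]/(f)\rtimes\Z^d$ is of type (b), and the
complement of its invariant $\Sigma$ is, up to sign, the union of the walls of
the normal fan of the polytope \cite{BS}. So this fan, up to linear
equivalence, is a quasi-isometry invariant among these groups.

Among groups outside the reach of \cite{EFW1,EFW2,P,O}, the closest earlier
results we know concern wreath products; see Genevois and Tessera \cite{GT}
and Dumoncel \cite{Du}.

\head{Remark:} We do not settle the rigidity problem for all solvable linear
groups. The hypothesis excludes height rank one, weights with a kernel in $Q$
(as in direct products), and other algebraic values of weights. We also do not
treat positive characteristic. In particular, our theorems are complementary
to those of \cite{EFW2} and \cite{O} and do not contain them.

\section{Height rigidity and what remains to be done}\label{sec:reduction}

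\head{Conventions.} Groups carry left invariant word metrics coming from
finite symmetric generating sets. The generating set of $G$ is $S$. We
identify $Q$ with $\Z^d\subset\R^d$, and primed letters refer to $G'$. An
\emph{$L$-quasi-isometry} is an $L$-Lipschitz map $\Phi$ for which there is an
$L$-Lipschitz map $\bar\Phi$ in the other direction such that both
compositions are within $L$ of the identity. Every quasi-isometry of finitely
generated groups is of this form for some $L$. The fibers of $\Phi$ have
bounded cardinality. Unless we indicate otherwise, the constants $C$ and
$\epsilon$ depend only on the groups and on $L$. The value of $C$ may change
from line to line.

\medskip
Both theorems follow from the next one, which is the main result of the paper.

\begin{theorem}\label{thm:height}
Let $G$ and $G'$ be transcendental of height rank at least $2$. For every $L$
there is a $B$ such that every $L$-quasi-isometry $\Phi:G\to G'$ satisfies
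\[
|\pi'\Phi(x)-\pi'\Phi(y)|\le B\qquad\text{whenever }\pi(x)=\pi(y).
\]
\end{theorem}

Applying the theorem to $\Phi$ and to $\bar\Phi$ gives
\begin{equation}\label{eq:base}
C^{-1}|\pi x-\pi y|-C\le|\pi'\Phi x-\pi'\Phi y|\le C|\pi x-\pi y|+C .
\end{equation}
So $\Phi$ covers a quasi-isometry $\Z^d\to\Z^{d'}$, and $d=d'$.

The rest of this section deduces the results of the introduction. The use of
invariant measures on spaces of quasi-isometries is due to Shalom \cite{Sh}.
The idea that a bounded height error gives a kernel of locally polynomial
growth, and hence elementary amenability, is taken from \cite{O}. Here the
induced map on heights need not be close to an affine map, so an additional
averaging step is required.

The $L$-quasi-isometries between two groups that send $1$ to $1$ form a
compact space under pointwise convergence. We call them \emph{normalized}. The
source group acts on this space by $(\Phi\cdot g)(k)=\Phi(g)^{-1}\Phi(gk)$. We
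write $o(t)$ for a quantity that, for every $\delta>0$, has size at most
$\delta t+C_\delta$.

\begin{lemma}\label{lem:linear}
Fix a $G$-invariant probability measure on the space of normalized
$L$-quasi-isometries $G\to G'$. For almost every $\Phi$ there is a linear
isomorphism $A_\Phi$, measurable in $\Phi$, with $\|A_\Phi^{\pm1}\|\le C$ and
\[
\pi'\Phi(g)=A_\Phi\,\pi(g)+o(|\pi(g)|).
\]
\end{lemma}

\head{Proof.} The function $c(g,\Phi)=\pi'\Phi(g)$ is an additive cocycle. By
Theorem~\ref{thm:height} it is uniformly bounded for $g\in N$. Put
$\eta(\Phi)=\sup_{u\in N}c(u,\Phi)$, with the supremum taken in each
coordinate. Then $\eta$ is bounded, and the cocycle
$c(g,\Phi)+\eta(\Phi\cdot g)-\eta(\Phi)$ vanishes on $N$. Since $N$ is normal,
this cocycle depends only on $\pi(g)$ and is an $N$-invariant function of
$\Phi$. It is therefore a cocycle, bounded on generators, for the action of
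$\Z^d$ on the $N$-invariant factor. Such a cocycle is almost everywhere linear
up to a sublinear error, by the ergodic theorem of Boivin and Derriennic
\cite{BD}. The bounds on $A_\Phi$ follow from (\ref{eq:base}). \qed

\head{Proof of Theorem~\ref{thm:rigid}.} Let $X$ and $Y$ be the spaces of
normalized $L$-quasi-isometries $\Gamma\to G$ and $G\to\Gamma$, with $L$ large
enough that both are nonempty. Amenability is a quasi-isometry invariant, so
there are invariant probability measures $\mu_X$ and $\mu_Y$. The action
\[
(\varphi,\psi)\cdot g=(\varphi\cdot\psi(g),\ \psi\cdot g)
\]
of $G$ preserves $\mu_X\times\mu_Y$, and the map
$(\varphi,\psi)\mapsto\varphi\circ\psi$ is equivariant. By
Lemma~\ref{lem:linear} and Fubini's theorem, we can fix $\psi$ so that the
conclusion of the lemma holds for $\varphi\circ\psi$ for almost every
$\varphi$. Put $P=\pi\circ\bar\psi:\Gamma\to\Z^d$. This map has coarsely dense
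image, and for almost every $\varphi$,
\begin{equation}\label{eq:asympt}
\pi\varphi(\gamma)=A(\varphi)P(\gamma)+o(|P(\gamma)|),\qquad
\|A(\varphi)^{\pm1}\|\le C .
\end{equation}
By (\ref{eq:base}), the quantities $1+|\pi\varphi(\gamma)|$ and
$1+|P(\gamma)|$ are comparable, uniformly in $\varphi$ and $\gamma$. We also
have the cocycle identity
\begin{equation}\label{eq:cocycle}
\pi\varphi(\gamma_0\gamma)=\pi\varphi(\gamma_0)+\pi(\varphi\cdot\gamma_0)(\gamma).
\end{equation}
Fix $\gamma_0$. The identity shows that
$|P(\gamma_0\gamma)|\le C|P(\gamma)|+C_{\gamma_0}$. Combining it with
(\ref{eq:asympt}) for $\varphi$ and for $\varphi\cdot\gamma_0$ gives
\[
P(\gamma_0\gamma)=A(\varphi)^{-1}A(\varphi\cdot\gamma_0)P(\gamma)+o(|P(\gamma)|).
\]
Since $P$ has coarsely dense image, the matrix
$\rho(\gamma_0)=A(\varphi)^{-1}A(\varphi\cdot\gamma_0)$ is the same for almost
every $\varphi$. Thus $\rho:\Gamma\to GL_d(\R)$ is a homomorphism. Its image
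is bounded, so it preserves an inner product. Define
\[
\tau(\gamma)=\int_X A(\varphi)^{-1}\pi\varphi(\gamma)\,d\mu_X(\varphi).
\]
By (\ref{eq:cocycle}),
$\tau(\gamma_0\gamma)=\tau(\gamma_0)+\rho(\gamma_0)\tau(\gamma)$. Hence
$(\rho,\tau)$ is an isometric action of $\Gamma$ on $\R^d$. By dominated
convergence,
\begin{equation}\label{eq:tau}
\tau(\gamma)=P(\gamma)+o(|P(\gamma)|).
\end{equation}

By (\ref{eq:tau}), every $v\in\R^d$ is within $o(|v|)$ of the orbit of $0$.
Any point can be moved by $\Gamma$ so that $0$ is an almost closest point of
this orbit, so the action is cocompact. The group $\rho(\Gamma)$ is amenable
and linear, hence virtually solvable \cite{T}. It has compact closure, so it
is virtually abelian. The image of $\Gamma$ is therefore virtually metabelian.

Let $K$ be the kernel of the action. By (\ref{eq:tau}), $P$ is bounded on $K$.
So there is a finite set $T\subset G$ such that each $\gamma\in K$ satisfies
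$\bar\psi(\gamma)\in u_\gamma T$ for some $u_\gamma\in N$. Let $\Lambda\le K$
be finitely generated. If $\gamma$ and $\gamma'$ are adjacent in its Cayley
graph, then $u_\gamma^{-1}u_{\gamma'}$ lies in a fixed finite subset of $N$.
This subset generates a nilpotent group, and $\gamma\mapsto u_\gamma$ has
fibers of bounded size. Hence $\Lambda$ has polynomial growth, and it is
virtually nilpotent by Gromov's theorem \cite{Gr}. \qed

\head{Proof of Theorem~\ref{thm:sigma}.} We regard characters of $Q$ as
characters of $G$ and use the standard criterion for $\Sigma$ (see \cite{St}).
Let $t\in G$ satisfy $\lambda(t)>0$. Then $\lambda\in\Sigma(G)$ if and only
if, for each $s\in S$, some path from $t$ to $st$ stays in
$\{\lambda>\min(0,\lambda(s))\}$.

Suppose that $\lambda\in\Sigma(G')$. Replace each edge of a path in $G'$ by a
translate of the corresponding path from the criterion. This raises the
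minimum of $\lambda$ by a definite amount and moves the path a bounded
distance. Iterating $O(n)$ times shows that any two points $y_1,y_2$ in the
ball of radius $n$ are joined, inside the ball of radius $O(n)$, by a path on
which $\lambda\ge\min(\lambda(y_1),\lambda(y_2))-O(1)$.

Since $G$ is amenable, Lemma~\ref{lem:linear} provides a quasi-isometry $\Phi$
with a linear part $A$. Put $\lambda_0=\lambda\circ A$ and choose $t\in G$
with $\lambda_0(t)>0$. For $s\in S$, join $\Phi(t^n)$ to $\Phi(st^n)$ as
above and apply $\bar\Phi$. We obtain a path from $t^n$ to $st^n$ on which
$\lambda_0\ge n\lambda_0(t)-o(n)$. For large $n$, this verifies the criterion
for $\lambda_0$ with the element $t^n$. The converse follows in the same way,
because $\bar\Phi$ has linear part $A^{-1}$. \qed

\head{Remarks on the proof:} As in \cite{EFW1} and \cite{O}, we first prove a
sublinear estimate and then improve it to a bounded one. Neither step uses
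coarse differentiation. The center of $N$ contains Hamming cubes with
$2^{n^2}$ points, on which any Lipschitz function concentrates at scale about
$n^{3/2}$. The image of such a cube records so much information near a single
height that a move of length $\epsilon n^2$ cannot carry it all to another
height. This gives the sublinear estimate in \S\ref{sec:sublinear}. In
\S\ref{sec:bounded}, an ultrametric argument bounds the height along one
central cyclic subgroup. That subgroup is then used in place of the cube.

\head{Recommendation to the reader:} The case $G=G'=\Z\wr\Z^2$ already shows
every step. In that case the cubes are the configurations of $0$'s and $1$'s
on a square. Lemma~\ref{lem:locate} then says that a nonzero configuration
cannot be supported in each of two distant sets.

\section{Geometric preliminaries}

Throughout this section, $G$ is transcendental of height rank $d\ge2$.

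\subsection{The first and last weights}\label{sub:weights}

Suppose that $u\in N$ has leading position $(i,j)$, and let $\chi$ be the
corresponding weight. For $g\in G$, the conjugate $gug^{-1}$ has the same
leading position, and its entry there is $\chi(g)u_{ij}$.

\head{The subgroup $Z$.} Let $(i,j)$ be the last position that occurs as a
leading position. Let $Z$ consist of $1$ and the elements of $N$ with this
leading position. Then $Z$ is a normal subgroup of $G$, and $u\mapsto u_{ij}$
embeds it in $(\C,+)$. Conjugation acts on this entry by the weight, so $Z$ is
central in $N$.

\head{The cocycle $\xi$.} Now let $(i,j)$ be the first position that occurs,
and let $\chi_0$ be its weight. The map $u\mapsto u_{ij}$ is a nonzero
homomorphism $N\to\C$. Fix $t\in G\setminus N$ and put
$\xi(g)=(gtg^{-1}t^{-1})_{ij}$. Then
\begin{equation}\label{eq:xi}
\xi(gk)=\xi(g)+\chi_0(g)\xi(k).
\end{equation}
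For $u\in N$ we have $\xi(u)=(1-\chi_0(t))u_{ij}$. So $\xi$ does not vanish on
$N$, and $\xi(gug^{-1})=\chi_0(g)\xi(u)$.

\subsection{Valuations and locations}

Valuations have been used to study the geometry of metabelian groups since the
work of Bieri and Strebel; see \cite{BS}. Let $F$ be the field generated by
the entries of the elements of $S$. Choose a transcendence basis
$x_1,\dots,x_k$ of $F$ over $\Q$, and put $F_l=\Q(x_j:j\ne l)$. Each $F/F_l$
is a function field in one variable. Its places are discrete valuations
$w:F^*\to\Z$, and they satisfy the product formula
\begin{equation}\label{eq:product}
\sum_w\deg(w)\,w(z)=0\qquad(z\in F^*).
\end{equation}
We set $w(0)=+\infty$. Let $\cW$ be the finite set of places, for all $l$
together, at which some entry of an element of $S$ has a pole. At every other
place, all entries of all elements of $G$ are integral.

A transcendental $z\in F$ is transcendental over some $F_l$, so it has a pole
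at some place. It follows that, for each weight $\chi$, the homomorphism
$q\mapsto(w(\chi(q)))_{w\in\cW}$ from $\Z^d$ to $\Z^{\cW}$ is injective. Hence
\begin{equation}\label{eq:span}
|q|\le C\max_{w\in\cW}|w(\chi(q))|\qquad(q\in Q).
\end{equation}

\begin{definition}
Let $u\in N$, $q\in\R^d$ and $\sigma\ge1$. We say that $u$ is
\emph{$\sigma$-located at $q$} if, for some $x\in G$, there is an edge path
from $x$ to $ux$ all of whose vertices have height within $\sigma$ of $q$.
\end{definition}

\begin{lemma}[Uniqueness of location]\label{lem:locate}
If $u\ne1$ is $\sigma$-located at both $q_1$ and $q_2$, then
$|q_1-q_2|\le C\sigma$.
\end{lemma}

The lengths of the two paths play no role in this statement.

\head{Proof.} Let $(i,j)$ be the leading position of $u$, and let $\chi$ be
its weight. A path from $x$ to $ux$ as in the definition gives an expression
$x^{-1}ux=s_1\cdots s_r$ with $s_l\in S$, in which every prefix has height of
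size at most $2\sigma$. Write $s_l=n_ld_l$ with $n_l$ unitriangular and $d_l$
diagonal, and put $D_l=d_1\cdots d_l$. Then $D_0=D_r=1$ and
\[
x^{-1}ux=\prod_{l=1}^r D_{l-1}n_lD_{l-1}^{-1}.
\]
The matrix $D_l$ depends only on the height of the $l$th prefix. So for
$w\in\cW$, each factor belongs to the set of unitriangular matrices $v$ with
$w(v_{ab})\ge-C\sigma(b-a)$ for all $a<b$. By the ultrametric inequality, this
set is closed under multiplication.

The leading entry of $x^{-1}ux$ is $z=\chi(x)^{-1}u_{ij}\ne0$. We have shown
that $w(z)\ge-C\sigma$ for $w\in\cW$, and $w(z)\ge0$ at all other places. By
(\ref{eq:product}), $|w(z)|\le C\sigma$ for all $w\in\cW$.

Apply this to the starting points $y_1$ and $y_2$ of the two paths. We get
$|w(\chi(y_1)/\chi(y_2))|\le C\sigma$ for all $w\in\cW$, and the lemma follows
from (\ref{eq:span}). \qed

\subsection{Central cubes}

Fix $a\in Z\setminus\{1\}$. Fix also $s,t\in G$ with linearly independent
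heights. This is where we need $d\ge2$. For an integer $\ell\ge1$, put
\[
a_{ij}=s^{\ell i}t^{\ell j}\,a\,t^{-\ell j}s^{-\ell i}\in Z .
\]

\begin{lemma}\label{lem:cube}
For each $n\ge2$ there is an $\ell\le C\log n$ such that the $2^{n^2}$
products
\[
\prod_{0\le i,j<n}a_{ij}^{e_{ij}},\qquad e_{ij}\in\{0,1\},
\]
are distinct.
\end{lemma}

\head{Proof.} Let $\alpha$ and $\beta$ be the values at $s$ and $t$ of the
weight of $Z$. No nontrivial monomial in $\alpha$ and $\beta$ is algebraic. If
two of the products coincide, then $U(\alpha^\ell,\beta^\ell)=0$ for a nonzero
polynomial $U$ with coefficients in $\{0,\pm1\}$ and at most $n^2$ terms. If
$\alpha$ and $\beta$ are algebraically independent, we can therefore take
$\ell=1$.

Otherwise their relations are generated by an irreducible
$f\in\Z[X^{\pm1},Y^{\pm1}]$. The components of the curve $V=\{f=0\}$ in
$(\C^*)^2$ are defined over $\overline\Q$ and are Galois conjugate. None of
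them is a coset of a subtorus, since then a nontrivial monomial in $\alpha$
and $\beta$ would be algebraic. Hence each component has finite stabilizer in
$(\C^*)^2$. So there is a $\kappa$ such that no irreducible curve lies in
$\zeta V$ for more than $\kappa$ values of $\zeta$.

Let $\Mah(f)$ be the logarithmic Mahler measure, which is the mean of
$\log|f|$ over the unit torus. It is additive on products, and it is
nonnegative on nonzero integer polynomials. An irreducible integer Laurent
polynomial of measure zero is, up to a unit, a cyclotomic polynomial evaluated
at a monomial \cite{Bo,Sm}. The components of its zero set are cosets of
subtori. Hence $\Mah(f)>0$.

The polynomial $U(X^\ell,Y^\ell)$ is divisible by $f$, and so by
$f(\zeta_1X,\zeta_2Y)$ for all $\ell$th roots of unity $\zeta_1,\zeta_2$. The
product $\Pi$ of these $\ell^2$ polynomials has integer coefficients, and it
is primitive by Gauss's lemma. Each of its irreducible factors over $\C$ has
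multiplicity at most $\kappa$. So $\Pi$ divides $U(X^\ell,Y^\ell)^\kappa$ over
$\C$, and therefore over $\Z$. It follows that
\[
\ell^2\Mah(f)=\Mah(\Pi)\le\kappa\Mah(U)\le2\kappa\log n .
\]
Any $\ell$ that violates this inequality has the required property. \qed

\medskip
Let $\cC_n\subset Z$ be the set of products in Lemma~\ref{lem:cube}. Each
$z\in\cC_n$ is the product of its $n$ \emph{rows} $\prod_ja_{ij}^{e_{ij}}$.
The $i$th row equals
\[
s^{\ell i}\,a^{e_{i0}}t^\ell a^{e_{i1}}t^\ell\cdots a^{e_{i,n-1}}\,
t^{-\ell(n-1)}s^{-\ell i},
\]
so it has word length at most $Cn\log n$. Under the uniform measure on
$\cC_n$, the rows are independent.

\section{The sublinear estimate}\label{sec:sublinear}

From now on, $\Phi:G\to G'$ is as in Theorem~\ref{thm:height}, and
$p=\pi'\circ\Phi$.

\begin{proposition}\label{prop:sublinear}
For all $x\in G$ and $b\in N$ we have $|p(xb)-p(x)|\le C|b|^{5/6}$.
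\end{proposition}

We compare $p$ with its averages over cubes,
\[
p_n(x)=\E_{z\in\cC_n}\,p(xz).
\]

\begin{lemma}[Transport lemma]\label{lem:transport}
There are $\epsilon>0$ and $n_0$ such that, for $n\ge n_0$, $x\in G$ and
$b\in N$ with $|b|\le\epsilon n^2$,
\[
|p_n(xb)-p_n(x)|\le Cn^{8/5}.
\]
\end{lemma}

\head{Proof.} Put $\sigma=n^{8/5}$. Since $Z$ is abelian, changing one row of
$z$ moves $xz$ by at most $Cn\log n$.

McDiarmid's inequality \cite{McD} concerns a real function of $n$ independent
variables that changes by at most $D$ when one variable is changed. Such a
function deviates from its mean by more than $r$ with probability at most
$2\exp(-2r^2/nD^2)$. We apply this to each coordinate of $p$. For every
$y\in G$ and all large $n$, it gives
\begin{equation}\label{eq:conc}
\Pr_{z\in\cC_n}\big(|p(yz)-p_n(y)|>\sigma\big)
\le 2d'\exp\Big(-\frac{n^{1/5}}{C\log^2n}\Big)\le\frac1{10n}.
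\end{equation}

Given $z,z_0\in\cC_n$ and $0\le k\le n$, let $z^{(k)}$ have the first $k$ rows
of $z$ and the remaining rows of $z_0$. Call the pair $(z,z_0)$ \emph{good} if
\[
|p(yz^{(k)})-p_n(y)|\le\sigma\qquad\text{for all $k$ and for }y\in\{x,xb\}.
\]
If $z$ and $z_0$ are independent and uniform, then each $z^{(k)}$ is uniform.
By (\ref{eq:conc}), at least half of all pairs are good. Fix $z_0$ so that the
set $\cD$ of $z$ with $(z,z_0)$ good has at least $2^{n^2-1}$ elements.

Consecutive points $\Phi(yz^{(k)})$ are at distance $O(n\log n)$, which is
small compared with $\sigma$. We join them by geodesics and obtain:
\begin{itemize}
\item[$(*)$] For $y\in\{x,xb\}$, any two points of $\Phi(y\cD)$ are joined by
a path whose heights are within $2\sigma$ of $p_n(y)$.
\end{itemize}

To each $z\in\cD$ we assign the pair
\[
\big(p(xz),\ \Phi(xz)^{-1}\Phi(xzb)\big)\in Q'\times G'.
\]
The first coordinate takes at most $C\sigma^{d'}$ values. The second has
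length at most $L|b|$, so it takes at most $e^{C|b|}$ values. The fibers of
$\Phi$ have bounded size. So if $\epsilon$ is small and $n$ is large, there
are $z_1,z_2\in\cD$ that are assigned the same pair and satisfy
$\Phi(xz_1)\ne\Phi(xz_2)$. Put
\[
u=\Phi(xz_1)\Phi(xz_2)^{-1}.
\]
Then $u\neq1$, and $u\in N'$ because the first coordinates agree. The second
coordinates also agree, and $z_i$ commutes with $b$. Hence
\[
u=\Phi(xbz_1)\Phi(xbz_2)^{-1}.
\]
By $(*)$, the element $u$ is $2\sigma$-located both at $p_n(x)$ and at
$p_n(xb)$. Now apply Lemma~\ref{lem:locate} in $G'$. \qed

\head{Proof of Proposition~\ref{prop:sublinear}.} Enlarge $n_0$ if necessary,
and let $n\ge n_0$. By grouping rows, we can write any element of $\cC_n$ or
$\cC_{2n}$ as a product of at most $C\log n$ elements of $N$, each of length
at most $\epsilon n^2$. Applying Lemma~\ref{lem:transport} to one factor at a
time gives
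\begin{align*}
|p_n(xz)-p_n(x)|&\le Cn^{8/5}\log n\qquad(z\in\cC_{2n}),\\
|p_{2n}(xz)-p_{2n}(x)|&\le Cn^{8/5}\log n\qquad(z\in\cC_{n}).
\end{align*}
The two cubes commute with each other, so
\[
\E_{z\in\cC_{2n}}\,p_n(xz)=\E_{z\in\cC_n}\,p_{2n}(xz).
\]
Therefore $|p_{2n}(x)-p_n(x)|\le Cn^{8/5}\log n$. Since
$|p_{n_0}(x)-p(x)|\le C$, summing over scales gives
\[
|p_n(x)-p(x)|\le Cn^{8/5}\log n\qquad\text{for all $x$ and all }n=2^kn_0 .
\]
Given $b\ne1$, take the least such $n$ with $|b|\le\epsilon n^2$. The last
estimate at $x$ and at $xb$, together with Lemma~\ref{lem:transport}, gives
$|p(xb)-p(x)|\le C|b|^{4/5}\log(2|b|)\le C|b|^{5/6}$. \qed

\section{Proof of Theorem \ref{thm:height}}\label{sec:bounded}

Recall that $a$ is a fixed nontrivial element of $Z$. It is central in $N$ and
has infinite order.

\subsection{Bounded height along a cyclic subgroup}

\begin{proposition}\label{prop:cyclic}
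For all $x\in G$ and $k\in\Z$ we have $|p(xa^k)-p(x)|\le C$.
\end{proposition}

\head{Proof.} In this proof, $\chi_0$, $\xi$ and $\cW$ refer to the target
$G'$. For $w\in\cW$, define a homomorphism $h:G'\to\Z$ by
$h(y)=w(\chi_0(y))$. By (\ref{eq:span}), it is enough to bound the oscillation
of $h\circ\Phi$ on $x\langle a\rangle$ for each $w$ with $h\ne0$. Fix such a
$w$. By (\ref{eq:xi}) and the ultrametric inequality,
\begin{equation}\label{eq:local}
w(\xi(y')-\xi(y))\ge h(y)-C\,d(y,y')\qquad(y,y'\in G').
\end{equation}
For a large number $R$, to be fixed below, put
\[
D_b(x)=\xi(\Phi(xb))-\xi(\Phi(x)),\qquad
\nu(x)=\min_{b\in N,\ |b|\le R}w(D_b(x)).
\]

\head{Step 1: the size of $\nu$.} We claim that there is an $\epsilon>0$ such
that, for all large $R$ and all $x$,
\begin{equation}\label{eq:nu}
h(\Phi x)-CR\le\nu(x)\le h(\Phi x)-\epsilon R .
\end{equation}
The lower bound follows from (\ref{eq:local}).

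For the upper bound, fix $g\in G'$ with $h(g)\le-1$ and $u\in N'$ with
$\xi(u)\ne0$. For $k\ge1$, let $y=\Phi(x)\,g^kug^{-k}$. Then
$\pi'(y)=p(x)$, $d(y,\Phi x)\le Ck$, and
\begin{equation}\label{eq:deep}
w(\xi(y)-\xi(\Phi x))=h(\Phi x)+kh(g)+w(\xi(u))\le h(\Phi x)-k+C .
\end{equation}
Proposition~\ref{prop:sublinear}, applied to $\bar\Phi$, shows that the height
of $\bar\Phi(y)$ is within $Ck^{5/6}$ of $\pi(x)$. So there is a $b\in N$ with
$d(xb,\bar\Phi y)\le Ck^{5/6}$. It satisfies $|b|\le Ck$ and
$d(\Phi(xb),y)\le Ck^{5/6}$. By (\ref{eq:local}),
\[
w(\xi(\Phi(xb))-\xi(y))\ge h(\Phi x)-Ck^{5/6}.
\]
For large $k$, this valuation is strictly larger than the one in
(\ref{eq:deep}). Hence $w(D_b(x))\le h(\Phi x)-k+C$. Taking $k$ to be a small
multiple of $R$ proves (\ref{eq:nu}).

\head{Step 2: invariance of $\nu$.} Let $b\in N$ with $|b|\le R$. Since $a$
commutes with $b$,
\[
D_b(xa)-D_b(x)=\big[\xi(\Phi(xba))-\xi(\Phi(xb))\big]
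-\big[\xi(\Phi(xa))-\xi(\Phi(x))\big].
\]
By Proposition~\ref{prop:sublinear},
$h(\Phi(xb))\ge h(\Phi x)-CR^{5/6}$. So (\ref{eq:local}) shows that both
brackets have valuation at least $h(\Phi x)-CR^{5/6}$.

Now fix $R$ so large that (\ref{eq:nu}) holds and $CR^{5/6}<\epsilon R$. Then
\[
w(D_b(xa)-D_b(x))>\nu(x)\qquad\text{for every $b\in N$ with }|b|\le R.
\]
By the ultrametric inequality, $\nu(xa)=\nu(x)$. This equality is exact and
holds for every $x$, so $\nu$ is constant on $x\langle a\rangle$. By
(\ref{eq:nu}), $h\circ\Phi$ oscillates by at most $CR$ on this coset. \qed

\subsection{Completing the proof}

Let $x\in G$, and let $b\in N$ be arbitrary. As $k$ ranges over $\Z$, the pair
\[
\big(p(xa^k),\ \Phi(xa^k)^{-1}\Phi(xa^kb)\big)
\]
takes only finitely many values. For the first coordinate this is
Proposition~\ref{prop:cyclic}, and the second has length at most $L|b|$. The
points $\Phi(xa^k)$ form an infinite set. So we can find $k$ and $l$ that give
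the same pair and satisfy $\Phi(xa^k)\ne\Phi(xa^l)$. As in the proof of
Lemma~\ref{lem:transport},
\[
u=\Phi(xa^k)\Phi(xa^l)^{-1}=\Phi(xba^k)\Phi(xba^l)^{-1}
\]
is a nontrivial element of $N'$.

Join consecutive points of $\Phi(x\langle a\rangle)$ by geodesics. By
Proposition~\ref{prop:cyclic}, the resulting path has heights within $C$ of
$p(x)$. Hence $u$ is $C$-located at $p(x)$. The same argument on the coset
$xb\langle a\rangle$ shows that $u$ is $C$-located at $p(xb)$. The integers
$k$ and $l$ depend on $b$, but these constants do not. By
Lemma~\ref{lem:locate},
\[
|p(xb)-p(x)|\le B,
\]
where $B$ depends only on $G$, $G'$ and $L$. \qed

\end{document}
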